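\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\C}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\x}{{\bf x}}
\newcommand{\h}{{\bf h}}
\newcommand{\kk}{{\bf k}}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

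\begin{document}

\begin{center}
{\LARGE The Divisor Axiom for Twisted Sectors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\tableofcontents

\section{Introduction}

Twisted sectors entered geometry through the work of Dixon, Harvey, Vafa
and Witten on strings moving in a quotient by a finite group \cite{DHVW}.
In string theory a twisted class of degree two is a deformation parameter
of the same kind as a K\"ahler class. Gromov-Witten theory has so far
treated the two differently. Chen and Ruan constructed the Gromov-Witten
invariants of an orbifold and proved the usual axioms with one exception:
their divisor axiom applies to $H^2(X)$ and not to the twisted part of
$H^2_{orb}(X)$ \cite[Theorem C]{CR}. The algebraic theory \cite{AGV} has the
same restriction. In this paper we prove a divisor axiom for the twisted
sectors of age one. It holds for every projective orbifold, in every genus
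and degree, and its coefficients are $p$-adic.

A second motivation is the crepant resolution conjecture. Bryan and Graber
\cite{BG} pointed out that their conjecture makes a surprising prediction:
the potential of a hard Lefschetz orbifold with a crepant resolution should
depend on the twisted variables of degree two through exponentials. This has
been confirmed by computing the potential in a number of cases, among them
symmetric products of $\C^2$ \cite{BG} and surface singularities of type $A$
\cite{CCIT} and type $D$ \cite{BM}. We obtain an arithmetic form of the
prediction directly from the moduli spaces. No resolution is needed.

We first explain what form the axiom can take. For $\beta\in H^2(X)$,
inserting $\beta$ at $k$ additional points multiplies an invariant of degree
$A$ by $\beta(A)^k$. The resulting numbers are the moments of a point mass.
For twisted $\beta$ one might hope to split the invariant into finitely many
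terms, each with its own ``twisted degree''. This is impossible, since a curve
of $A_1$ singularities already produces the tangent numbers, which grow
factorially. The tangent numbers are, however, the moments of a $p$-adic
measure. We show that this is what happens in general.

By a projective orbifold we mean a connected smooth proper Deligne-Mumford
stack $X$ over $\C$ with projective coarse space $|X|$. Let $N$ be the least
common multiple of the orders of its local groups. For a sector $X_{(h)}$, the
{\em weights} $a_i=a_i(h)\in[0,1)$ are the numbers for which $h$ acts on $TX$
with eigenvalues $\exp(2\pi\sqrt{-1}\,a_i)$. Their sum $\iota(h)$ is the age,
or degree shifting number. Let $H$ be the free abelian group generated by the
fundamental classes $1_h$ of the sectors of age one. If $X$ is reduced, then
$H$ and $H^2(X)$ span all classes of even parity in $H^2_{orb}(X)$.

We call a prime $p$ {\em ordinary} if $p\nmid N$ and $\iota(h^p)=\iota(h)$ for
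every sector. Every prime $p\equiv1\pmod N$ is ordinary. Fix an ordinary $p$.
Let $W$ be the ring of Witt vectors of $\overline{\bf F}_p$, with Frobenius
$\varphi$, and let $\Gamma_p$ be Morita's gamma function. Define
$\Phi:H\otimes W\to H\otimes W$ by
\begin{equation}\label{Phi}
\Phi(c\,1_h)=\varphi(c)\,\gamma(h)\,1_{h^p},\qquad
\gamma(h)=-\prod_i\bigl(-\Gamma_p(1-\{pa_i\})\bigr),
\end{equation}
where $\{\cdot\}$ is the fractional part. The fixed vectors of $\Phi$ form a
free $\Z_p$-module $L$ with $L\otimes_{\Z_p}W=H\otimes W$. The group of
{\em twisted degrees} is
$$\Delta={\rm Hom}(L,\Z_p).$$
Each $\beta\in H\otimes W$ is a linear function $\delta\mapsto\beta(\delta)$
from $\Delta$ to $W$.

Let $\alpha=(\alpha_1,\dots,\alpha_n)$ be classes in $H^*_{orb}(X;\Q)$ and let
$K\in H^*(\M_{g,n};\Q)$, with $K=1$ if $2g-2+n\le0$. We write
$\Psi_{g,A}(K;\alpha\mid\beta_1\cdots\beta_k)$ for the orbifold Gromov-Witten
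invariant with $n+k$ marked points and insertions $\alpha_i$ and $\beta_j$, the
class $K$ being pulled back by the forgetful map. A product to the right of
the bar always denotes a list of insertions.

\medskip\noindent
{\bf Theorem A (Theorem \ref{measure}).} {\it Let $X$ be a projective orbifold,
and suppose that $A\ne0$ or $2g-2+n>0$. Given $K$ and $\alpha$, there is an
integer $D\ge1$ with the following property. For every ordinary prime $p$ there
is a unique measure $\mu=\mu_{g,A}(K;\alpha)$ on $\Delta$, with values in
$D^{-1}W$, such that
$$\Psi_{g,A}(K;\alpha\mid\beta_1\cdots\beta_k)
=\int_\Delta\beta_1(\delta)\cdots\beta_k(\delta)\,d\mu(\delta)$$
for all $k\ge0$ and all $\beta_1,\dots,\beta_k\in H$.}
\medskip

Thus each orbifold Gromov-Witten invariant is the total mass of a measure on
twisted degrees.

\medskip\noindent
{\bf Theorem B (Theorem \ref{axioms}).} {\it The measures $\mu_{g,A}$ satisfy
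the deformation invariance, point and splitting axioms, with convolution as the
product. They also satisfy the divisor axiom: for $\beta_0\in H^2(X;\Q)$ and
$\beta\in H\otimes\Q$,
$$\mu_{g,A}(\pi^*K;\alpha,\beta_0+\beta)
=\bigl(\beta_0(A)+\beta(\delta)\bigr)\,\mu_{g,A}(K;\alpha).$$
They define an associative quantum product over the Novikov ring with
coefficients in the Iwasawa algebra $W[[\Delta]][1/p]$.}
\medskip

The next two consequences concern the original rational invariants. The integer
$D$ is that of Theorem A.

\medskip\noindent
{\bf Theorem C (Theorem \ref{kummer}).} {\it Let $p\nmid D$ be ordinary. Let
$X_{(h)}$ have age one, and let $c$ be an integer congruent to
$-\prod_i\fl{pa_i}!$ modulo $p$. For every $m\ge0$ and every monomial $P$ in
elements of $H$,
$$\Psi_{g,A}\bigl(K;\alpha\mid P\cdot((1_h)^p-c\,1_{h^p})^m\bigr)\equiv0
\pmod{p^m}.$$}

Recall that $X$ is {\em hard Lefschetz} if $\iota(h)=\iota(h^{-1})$ for all
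sectors. The nonzero weights of a sector of age one are then $a_h$ and $1-a_h$.
Put $\xi=\exp(\pi\sqrt{-1}/N)$. Let $\chi$ be a $\Z[\xi]$-valued function on
these sectors such that $\xi\mapsto\xi^j$ carries $\chi(h)$ to $\chi(h^j)$ for
all $j$ prime to $2N$. The character of an orbifold vector bundle is an example.
Set
$$\beta_\chi=\sum_h2\sqrt{-1}\,\sin(\pi a_h)\,\chi(h)\,1_h .$$
These classes span $H\otimes\C$. Their coefficients have the form that appears
in the McKay change of variables of \cite{BG}.

\medskip\noindent
{\bf Theorem D (Theorem \ref{HL}).} {\it If $X$ is hard Lefschetz, then for any
such $\chi_1,\dots,\chi_l$,
$$\Psi_{g,A}\Bigl(K;\alpha\Bigm|\exp\sum_j\beta_{\chi_j}\log q_j\Bigr)\in
D^{-1}\,\Z[\xi,\tfrac1{2N}][[q_1-1,\dots,q_l-1]].$$}

Theorem A fails for nonordinary primes, and it has no analogue with compactly
supported complex measures (section 3.5). We do not treat symplectic orbifolds
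that are not projective. Nor do we treat divisors on twisted sectors of age
zero, which occur only when $X$ is not reduced; for banded gerbes see \cite{TT}.

The proof takes the twisted marked points to be unordered. The virtual structure
sheaf of the resulting moduli space is an integral object, and Kawasaki's
formula expresses it through stable maps with a symmetry. In section 2 we show
that, for ordinary $p$, the relevant loci of maps with a symmetry of $p$-power
order never exceed the expected virtual dimension, and we compute the loci that
attain it. In section 3 we sum their contributions. The sum is governed by the
logarithm of a formal group, which a residue calculation identifies with a formal
torus. The appendix collects the $p$-adic background.

Unordered marked points are the basis of Givental's permutation-equivariant
quantum $K$-theory \cite{Gi}, and our way of cutting a symmetric curve into pieces
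follows Givental and Tonita \cite{GT}. Spheres with $p$ symmetrically placed
points also underlie quantum Steenrod operations and their relation to
$p$-curvature \cite{SW}, \cite{Le}. The function $\Gamma_p$ appears in
conjectural Frobenius structures on quantum connections \cite{BPS}. The
functional equation in section 3.2 is of the type studied by Hazewinkel \cite{Ha}.

\section{Symmetric Orbifold Stable Maps}

\subsection{Unordered marked points}

We use the algebraic moduli spaces and virtual classes of \cite{AV}, \cite{AGV}.
Fix $g$, $n$, a class $A\in H_2(|X|;\Z)$ and a type
$\x=(X_{(x_1)},\dots,X_{(x_n)})$, with $A\neq0$ or $2g-2+n>0$. For a list $\h$ of
sectors of age one, let $\M(\h)$ be the moduli stack of orbifold stable maps
$f:\cC\to X$ of genus $g$, degree $A$ and type $(\x,\h)$. The points marked by
$\h$ are called {\em extra}. The complex virtual dimension
$$d=c_1(TX)\cdot A+(\dim X-3)(1-g)+n-\iota(\x),\qquad
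\iota(\x)=\sum_i\iota(x_i),$$
does not depend on $\h$. The virtual tangent space at $f$ is
\begin{equation}\label{tvir}
T^{vir}={\rm Def}(\cC)-{\rm aut}(\cC)+H^0(\cC,f^*TX)-H^1(\cC,f^*TX),
\end{equation}
where the first two terms refer to the marked orbicurve. The stack $\M(\h)$ has a
projective coarse space \cite{AV}. It is a quotient stack, because $X$ is one
\cite{Kr}, \cite{AGOT}.

Put $\B=\M_{g,n}(|X|,A)$. Passing to coarse spaces, forgetting the extra points and
stabilizing gives a morphism $\M(\h)\to\B$. Together with the first $n$ evaluation
maps it gives a morphism to a projective scheme,
$$\rho:\M(\h)\to B=|\B|\times\prod_i|X_{(x_i)}|.$$
Define a linear map $Z$ from the symmetric algebra of $H$ to $H_{2d}(B;\Q)$ by
$$Z(1_{h_1}\cdots1_{h_k})=\rho_*[\M(h_1,\dots,h_k)]^{vir}.$$
If $\alpha_i\in H^*(X_{(x_i)})$, then $\Psi_{g,A}(K;\alpha\mid P)$ is the pairing of
$Z(P)$ with a class $\theta\in H^*(B;\Q)$ that does not depend on $P$.

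Now choose sectors $h_1,\dots,h_J$ of age one, repetitions allowed, and call the
indices $1,\dots,J$ {\em colours}. For $\kk=(k_1,\dots,k_J)$, let $\h$ consist of
$k_j$ copies of $h_j$ for each $j$, and put
$$\Y_\kk=[\M(\h)/S_{k_1}\times\cdots\times S_{k_J}].$$
The obstruction theory and the maps to $\B$ and $B$ are defined on $\Y_\kk$ in the
same way. From now on $p$ is ordinary.

\begin{definition}
A {\em symmetric map} is a pair $(f,\sigma)$, where $f$ is a point of $\Y_\kk$ and
$\sigma$ is an automorphism of $f$ of $p$-power order that induces the identity on
the image of $f$ in $\B$. We allow $\sigma=1$.
\end{definition}

Symmetric maps form an open and closed substack $\I_\kk$ of the inertia stack of
$\Y_\kk$. The $\sigma$-invariant part of the obstruction theory defines its virtual
class. We denote the moving part of $T^{vir}$ by $\cN$.

\begin{lemma}\label{tame}
Let a cyclic $p$-group act on a representable map from an orbicurve to $X$.
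\begin{enumerate}
\item An element that acts trivially on the coarse curve acts trivially on the map.
\item The map descends to the quotient curve. If a smooth point has monodromy $y$
and ramification index $q$ over the quotient, then its image has monodromy
$y^{1/q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The automorphisms that are trivial on the coarse curve are built from the cyclic
groups at the orbifold nodes and from subgroups of local groups of $X$. They form a
group of order prime to $p$. This proves (1). The map factors through the stack
quotient. Homomorphisms from $p$-groups to local groups of $X$ are trivial, so we may
remove the $p$-parts of all stabilizers of this quotient. A small loop around the
given point covers a small loop around its image $q$ times, which gives (2).
\end{proof}

\subsection{The virtual dimension}

Let $(f,\sigma)$ be a symmetric map with coarse domain $C$. A component of $C$ is
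{\em essential} if it is not contracted in the image of $f$ in $\B$. Such components
exist, and $\sigma$ is the identity on them. The rest of $C$ consists of trees of
rational curves of degree zero, each attached at one or two points. In particular no
power of $\sigma$ exchanges the branches of a node, and $C'=C/\langle\sigma\rangle$
is a nodal curve of arithmetic genus $g$.

A node of $C$ is {\em rigid} if its stabilizer in $\langle\sigma\rangle$ acts
nontrivially on the tensor product of the two tangent lines. These are the nodes that
cannot be smoothed equivariantly. A smooth unmarked point is a {\em free pole} if its
stabilizer acts nontrivially on its tangent line. Let $u$ and $b$ be the numbers of
$\sigma$-orbits of rigid nodes and of free poles.

\begin{lemma}\label{dim}
The virtual dimension of $\I_\kk$ at $(f,\sigma)$ is $d+b-u$.
\end{lemma}

\begin{proof}
Let $k'$ be the number of orbits of extra points. The invariant part of
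${\rm Def}(\cC)-{\rm aut}(\cC)$ is computed by deforming $C'$, with the images of the
marked points and free poles, while keeping the rigid nodes. Its dimension is
$3g-3+n+k'+b-u$. The orbifold structure at a node plays no role here, since its order
is prime to $p$.

To compute the invariant part of $\chi(\cC,f^*TX)$, normalize the curve and apply
orbifold Riemann-Roch on each component of the quotient, using Lemma \ref{tame}. The
map has nonzero degree only on essential components. A free pole has trivial
monodromy in the quotient. At all other special points the monodromy $y$ is replaced
by some $y^{1/q}$, which has the same age because $p$ is ordinary. Hence an orbit of
nodes with monodromy $y$ contributes
$$-\iota(y)-\iota(y^{-1})-\dim X_{(y)}=-\dim X,$$
whether or not it is rigid. The invariant part therefore has dimension
$$c_1(TX)\cdot A+(1-g)\dim X-\iota(\x)-k'.$$
Adding the two dimensions proves the lemma.
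\end{proof}

Cut $C$ at its rigid nodes and call the connected parts {\em pieces}. The
combinatorial type of this decomposition is locally constant on $\I_\kk$. A power of
$\sigma$ that is the identity on one component of a piece is the identity on the whole
piece, since the nodes inside the piece are not rigid.

A piece $R$ is {\em rotating} if its stabilizer acts on it through a group of order
$q>1$. It then contains no essential component, so it has genus zero and degree zero.
It can be smoothed equivariantly to $\PP^1$ with a rotation of order $q$. Hence exactly
two smooth points of $R$ are fixed, and all other smooth points have orbits of size $q$.
We call the two fixed points the {\em poles} of $R$. Every free pole of $C$ is a pole of
a rotating piece.

\begin{proposition}\label{tree}
Every component of $\I_\kk$ has virtual dimension at most $d$. On a component of
virtual dimension $d$ the pieces form a tree with the following properties.
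\begin{enumerate}
\item One piece, the {\em core}, contains all essential components and the first $n$
marked points, and $\sigma$ acts trivially on it.
\item Every other piece is rotating. One of its poles is free. The other, its
{\em root}, is the node leading towards the core.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $R$ be a rotating piece. It lies in a contracted tree attached at one or two
points. For each attaching point there is a unique node through which one leaves $R$ to
reach it. The stabilizer of $R$ fixes this node, so the node is a pole. Thus $R$ has at
most one free pole. If it has one, its other pole is a rigid node that separates $R$
from all essential components. Call this node the root of $R$.

Distinct pieces have distinct roots, because the essential components lie on one side
of a root. So free poles inject equivariantly into rigid nodes, and $b\le u$. If $b=u$,
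every rigid node is a root. The pieces then form a tree, and exactly one of them has no
root. This piece contains the essential components. Any marked point outside it is moved
by $\sigma$, so it also contains the first $n$ marked points.
\end{proof}

\subsection{Classification of the contributing components}

We now consider only components of virtual dimension $d$. For a rotating piece $R$, let
$j(R)$ be the number of orbits, under its stabilizer, of marked points and rigid nodes
on $R$ other than the root. Stability gives $j(R)\ge1$. We call a component of $\I_\kk$
{\em simple} if $j(R)=1$ for all rotating pieces.

\begin{lemma}\label{vanish}
If a component $\I$ of virtual dimension $d$ is not simple, then $\rho_*[\I]^{vir}=0$.
\end{lemma}

\begin{proof}
After a finite \'etale cover we may label the orbits of pieces and special points. By
Lemma \ref{tame}, the quotient of a rotating piece $R$ of order $q$, with both poles
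marked, is a point of $\M_{0,j(R)+2}(X,0)$. It is untwisted at the free pole. Form the
fibre product $\cP$ of these stacks, one for each orbit of rotating pieces, and of the
moduli stack of the core. The product is taken over one copy of the rigidified inertia
stack of $X$ for each orbit of rigid nodes. Monodromy $y$ at the root of the quotient of
$R$ is matched with $y^{-q}$ on the adjacent piece. Give $\cP$ the Gysin pull-back of the
product of the virtual classes.

We obtain a morphism $\I\to\cP$. A rotating piece is recovered from its quotient as the
cyclic cover of degree $q$ branched at the poles. In families, forming this cover amounts
\'etale locally to extracting a $q$-th root of the smoothing parameter of each node that
separates the poles. Thus $\I\to\cP$ is flat and quasi-finite, and is \'etale locally a
base change of a flat morphism between the smooth stacks of domain curves. The invariant
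part of $R\Gamma(\cC,f^*TX)$ is computed on the quotients. By the normalization sequence,
the relative obstruction theory of $\I$ is therefore pulled back from that of $\cP$. So
$[\I]^{vir}$ is the flat pull-back of $[\cP]^{vir}$.

Suppose $j(R)\ge2$. Then we can forget the free pole of the quotient of $R$. This
forgetful map is the universal curve over $\M_{0,j(R)+1}(X,0)$, and it pulls back the
virtual class \cite{AGV}. Hence $[\I]^{vir}$ is the pull-back of a cycle under a proper
flat morphism of relative dimension one. The map $\rho$ factors through this morphism,
since it depends only on the core. The push-forward therefore vanishes.
\end{proof}

On a simple component, the curve consists of the core and a number of {\em tails}. A tail
has a colour $j$ and consists of $m$ levels of rotating spheres, each level being a single
$\sigma$-orbit. Each sphere of level $1$ carries $q_1$ extra points. Each sphere of level
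$\nu>1$ carries $q_\nu$ spheres of level $\nu-1$. The unique sphere of level $m$ is
attached to the core. We regard an extra point on the core as a tail with $m=0$.

Let $t_\nu$ be the eigenvalue of $\sigma^{q_{\nu+1}\cdots q_m}$ on the tangent line of a
sphere of level $\nu$ at its root. It is a root of unity of order $q_\nu>1$. We call
$(j;t_1,\dots,t_m)$ the {\em type} of the tail. The quotient of each sphere has three
special points, one of them untwisted. It follows that the $q_\nu$ special points on a
sphere of level $\nu$ have monodromy $h_j^{q_1\cdots q_{\nu-1}}$. The core has monodromy
$h_j^{q_1\cdots q_m}$ where the tail is attached. All these sectors have age one.

Write $(t)_M=\prod_{v=1}^M(1-t^v)$. For a sector of age one with $h$ of order $r$, and a
root of unity $t$ of order $q=p^e>1$, put
\begin{equation}\label{omega}
\omega(t,h)=-\kappa(t)\,\frac{\prod_i(t)_{\fl{qa_i(h)}}}{q},\qquad
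\kappa(t)=\frac{t-1}{r(1-t^{-1/r})}.
\end{equation}
Here $t^{1/r}$ is the unique $r$-th root of $t$ of $p$-power order.

\begin{proposition}\label{weight}
Let $\I\subset\I_\kk$ be the union of the simple components with a given collection of
tail types. Let $\h'$ list the monodromies of the core at the tails, and let $G$ be the
group of permutations of the tails that preserve types. Then
$$\rho_*\frac{[\I]^{vir}}{\det(1-\sigma\,|\,\cN^\vee)}
=\frac1{|G|}\ \prod_{\rm tails}\ \prod_{\nu=1}^m
\frac{\omega(t_\nu,h_j^{q_1\cdots q_{\nu-1}})}{q_\nu}\ \cdot\ \rho_*[\M(\h')]^{vir}.$$
\end{proposition}

\begin{proof}
The moduli stack of three-pointed constant maps with monodromies $(1,h,h^{-1})$ is the
sector $X_{(h)}$, with no obstruction. By the description in the proof of Lemma
\ref{vanish}, the morphism $\I\to[\M(\h')/G]$ is \'etale and pulls back the virtual class.
We compute its degree and the determinant. Both are products over the tails.

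Consider first a tail with one level, with eigenvalue $t$ of order $q$ and monodromy $h$
of order $r$. Given the core, such a tail exists and is unique up to isomorphism, because
$y\mapsto y^q$ is an automorphism of the inertia stack. The automorphisms of the tail that
fix its coarse curve form the centralizer $C(h)$ of $h$ in the local group. The tail is
glued to the core over the rigidified inertia stack, where the automorphism group is
$C(h)/\langle h\rangle$. Together with the $q$ rotations, this leaves $rq$ automorphisms
that are trivial on the core. They commute with $\sigma$. So the degree is $1/(rq)$.

Choose a coordinate $z$ on the sphere with the free pole at $0$, the root at $\infty$ and
the special points at $z^q=1$. Then $\sigma$ acts by $z\mapsto t^{-1}z$. The moving part of
\eqref{tvir} has three summands.
\begin{enumerate}
\item The smoothing of the orbifold node has eigenvalue $t^{1/r}$.
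\item Motions of the $q$ points give the regular representation. The vector fields
$z\partial_z$ and $\partial_z$ remove the eigenvalues $1$ and $t^{-1}$. This leaves
$t,t^2,\dots,t^{q-2}$.
\item Split $f^*TX$ into eigenlines of $h$. The sections over $z\ne\infty$ of a line of
weight $a$ are $(1-z^q)^a\,\C[z]$. The generator $(1-z^q)^a$ is invariant, since $\sigma$
acts trivially on the fibre at $0$. A section extends over $\infty$ when it is bounded
there. Hence $H^1$ has the basis $(1-z^q)^az^{-v}$, $1\le v\le\fl{qa}$, with eigenvalues
$t^{-v}$. The group $H^0$ cancels against the gluing condition at the root.
\end{enumerate}
Since $\prod_{v=1}^{q-2}(1-t^{-v})=q/(1-t)$, the degree divided by the determinant is
$$\frac1{rq}\cdot\frac{\prod_i(t)_{\fl{qa_i}}}{(1-t^{-1/r})\,q/(1-t)}
=\frac{\omega(t,h)}q .$$

Now let the tail have $m>1$ levels. The sphere of level $m$ contributes as above. The
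automorphism $\sigma$ permutes cyclically the $q_m$ subtails attached to it. Giving these
subtails with the action of $\sigma$ is equivalent to giving one subtail with the action of
$\sigma^{q_m}$. So the degrees multiply. Moreover the subtails contribute to $\cN$ the
representation induced from the moving part $\cN'$ of one of them, and
$$\det(1-\sigma\,|\,{\rm Ind}\,\cN'^{\vee})=\det(1-\sigma^{q_m}\,|\,\cN'^\vee).$$
The proposition follows by induction on $m$.
\end{proof}

\section{Twisted Degrees and the Divisor Axiom}

\subsection{Review of Kawasaki's formula}

Let $G_0(B)$ be the Grothendieck group of coherent sheaves on a projective scheme $B$, and
let $\tau:G_0(B)\to H_*(B;\Q)$ be the Riemann-Roch map. It factors through topological
$K$-homology \cite{BFM}. Its image is therefore a finitely generated group.

Let $\Y$ be a Deligne-Mumford quotient stack with projective coarse space, and let $I\Y$ be
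its inertia stack. The pull-back to $I\Y$ of a vector bundle $V$ splits into eigenbundles
$V_\zeta$ of the tautological automorphism. Put
$\Ch(V)=\sum_\zeta\zeta\,{\rm ch}(V_\zeta)$. This is a ring homomorphism.

\begin{theorem}\label{kawasaki}
Suppose that $\Y$ has a perfect obstruction theory, with virtual structure sheaf
$\cO^{vir}$. Let $T^{fix}$ and $\cN$ be the invariant and moving parts of $T^{vir}$ on $I\Y$.
For a morphism $\rho:\Y\to B$ and $V\in K^0(\Y)$,
$$\tau\bigl(\rho_*(V\otimes\cO^{vir})\bigr)
=\rho_*\left(\frac{\Ch(V)\,{\rm td}(T^{fix})}{\Ch(\lambda_{-1}\cN^\vee)}
\cap[I\Y]^{vir}\right)\quad\text{in }H_*(B;\C).$$
\end{theorem}

This is the virtual form of Kawasaki's formula \cite{Ka}. For $B$ a point it is due to Tonita
\cite{To}. The form above is the Riemann-Roch theorem for quotient stacks \cite{Toe},
\cite{EG}, combined with the virtual localization and virtual Riemann-Roch theorems of
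\cite{RS}.

We shall choose $V$ so as to keep only the symmetric maps.

\begin{lemma}\label{idem}
There is $\epsilon_p\in K^0(\Y)\otimes\Z_{(p)}$ such that $\Ch(\epsilon_p)$ is $1$ on the
components of $I\Y$ of $p$-power order and $0$ on the others. There is
$\epsilon_0\in K^0(\Y)\otimes\Q$ such that $\Ch(\epsilon_0)$ is $1$ on $\Y\subset I\Y$ and $0$
elsewhere.
\end{lemma}

\begin{proof}
Since $\Y$ is a quotient stack, it has a vector bundle $V$, of rank $v$ say, on which all
stabilizers act faithfully. Map $\Z_{(p)}[e_1,\dots,e_v]$ to $K^0(\Y)\otimes\Z_{(p)}$ by
$e_i\mapsto\bigwedge^iV$. For a component of $I\Y$ with automorphism $\sigma$, let
$\mathfrak a_\sigma$ be the kernel of $e_i\mapsto{\rm tr}(\sigma|\bigwedge^iV)$.

The quotient by $\mathfrak a_\sigma$ is finite over $\Z_{(p)}$. So a maximal ideal containing
$\mathfrak a_\sigma$ is given by a reduction of the characteristic polynomial of $\sigma$ at a
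prime above $p$. This reduction is $(x-1)^v$ exactly when $\sigma$ has $p$-power order. Hence
the product $\mathfrak a'$ of the $\mathfrak a_\sigma$ with $\sigma$ of $p$-power order is
comaximal with the product $\mathfrak a''$ of the others.

Take $m>\dim\Y$, and take $\epsilon_p$ congruent to $1$ modulo $(\mathfrak a')^m$ and to $0$
modulo $(\mathfrak a'')^m$. On the component of $\sigma$, the map $\Ch$ sends
$\mathfrak a_\sigma$ to classes of positive degree, so it kills $\mathfrak a_\sigma^m$. This
proves the first claim. The second is proved in the same way over $\Q$.
\end{proof}

\subsection{Construction of an integral series}

For $e\ge1$ define a linear operator $w_e$ on $H\otimes\Q$ by
$$w_e1_h=w_e(h)\,1_{h^{p^e}},\qquad w_e(h)=\sum_{t\text{ of order }p^e}\omega(t,h).$$
Define $\ell_h(T)\in T\,(H\otimes\Q)[[T]]$ by the functional equation
\begin{equation}\label{ell}
\ell_h(T)=T\,1_h+\sum_{e\ge1}p^{-e}\,w_e\,\ell_h(T^{p^e}).
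\end{equation}

\begin{proposition}\label{integral}
There is a finitely generated subgroup $\Lambda\subset H_{2d}(B;\Q)$, depending only on
$X,g,n,A,\x$, such that for every ordinary $p$ and all sectors $h_1,\dots,h_J$ of age one,
$$Z\Bigl(\exp\sum_{j=1}^J\ell_{h_j}(T_j)\Bigr)\in
(\Lambda\otimes\Z_{(p)})[[T_1,\dots,T_J]].$$
\end{proposition}

\begin{proof}
Choose $\epsilon_0$ as in Lemma \ref{idem} for the stack $\B$, and let $D_0$ be a denominator
for it. Let $\tau_d$ be the component of $\tau$ in $H_{2d}$, and put
$\Lambda=D_0^{-1}\tau_d(G_0(B))$. This group does not depend on $p$ or on the extra points.

Choose $\epsilon_p$ for the stack $\Y_\kk$, and pull $\epsilon_0$ back to $\Y_\kk$. Then
$$z_\kk=\tau_d\bigl(\rho_*(\epsilon_0\epsilon_p\otimes\cO^{vir})\bigr)
\in\Lambda\otimes\Z_{(p)}.$$
The class $\Ch(\epsilon_0\epsilon_p)$ is the characteristic function of $\I_\kk$. Apply Theorem
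\ref{kawasaki}. By Proposition \ref{tree}, no component of $\I_\kk$ has virtual dimension above
$d$. So only the components of virtual dimension $d$ contribute to $\tau_d$, and each
contributes through the constant term $\det(1-\sigma|\cN^\vee)^{-1}$ of the integrand. By Lemma
\ref{vanish}, only the simple components remain.

Iterating \eqref{ell} shows that $\ell_{h_j}(T_j)$ is the sum, over all tail types
$(j;t_1,\dots,t_m)$, of
$$\prod_{\nu=1}^m\frac{\omega(t_\nu,h_j^{q_1\cdots q_{\nu-1}})}{q_\nu}\cdot
T_j^{q_1\cdots q_m}\,1_{h_j^{q_1\cdots q_m}}.$$
The exponent of $T_j$ is the number of extra points on the tail. Proposition \ref{weight} now
gives $\sum_\kk z_\kk T^\kk=Z(\exp\sum_j\ell_{h_j}(T_j))$.
\end{proof}

\subsection{Computation of the Frobenius}

Since $p$ is ordinary, the weights of a sector of age one satisfy
\begin{equation}\label{floor}
\sum_i\fl{p^ma_i}=p^m-\iota(h^{p^m})=p^m-1\qquad(m\ge0).
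\end{equation}

\begin{lemma}\label{trace}
$w_e(h)\in p^{e-1}\Z_p$.
\end{lemma}

\begin{proof}
Let $t$ have order $q=p^e$. The valuation of $1-t^v$ depends only on the power of $p$ dividing
$v$. For each $s\le e$, the product $\prod_i(t)_{\fl{qa_i}}$ has $q/p^s-1$ factors with
$p^s\mid v$, by \eqref{floor}. The same is true of $(t)_{q-1}=q$. The number $\kappa(t)$ is a
unit as well. Hence $\omega(t,h)$ is a unit of $\Z_p[t]$. Its trace is $w_e(h)$, and the trace of
every power of $t$ is divisible by $p^{e-1}$.
\end{proof}

Let $U$ be the linear automorphism of $H\otimes\Z_p$ with $U1_h=\gamma(h)1_{h^p}$. Then
$\Phi=U\varphi=\varphi U$ on $H\otimes W$.

\begin{proposition}\label{unitroot}
$\sum_{e\ge1}w_eU^{-e}=1$.
\end{proposition}

\begin{proof}
For $m\ge0$ put
$$c_m(h)=\frac{\prod_i\fl{p^ma_i}!}{(p^m-1)!}.$$
By \eqref{floor} and \eqref{gammadef}, the signs and the powers of $p$ cancel in
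$$\frac{c_m(h)}{c_{m-1}(h)}
=\frac{\prod_i\bigl(-\Gamma_p(1+\fl{p^ma_i})\bigr)}{-\Gamma_p(p^m)}.$$
Since $c_0(h)=1$, all $c_m(h)$ are $p$-adic units. We have $\fl{p^ma_i}\equiv-\{p^ma_i\}$ modulo
$p^m\Z_p$. By continuity of $\Gamma_p$,
\begin{equation}\label{ratio}
c_m(h)/c_{m-1}(h)-\gamma(h^{p^{m-1}})\longrightarrow0\qquad(m\to\infty).
\end{equation}

Let $Q=p^m$. The binomial series makes $\kappa(t)$ an element of $\Z_p[[t-1]]$ with
$\kappa(1)=1$. Its values at roots of unity of $p$-power order are those used in \eqref{omega}.
On the $p$-adic disc $|t-1|<1$ consider the form
$$\eta=\kappa(t)\,\frac{\prod_i(t)_{\fl{Qa_i}}}{(t)_Q}\,\frac{dt}t .$$
By Lemma \ref{residue}, the sum of its residues lies in $\Z_p$. Its poles are roots of unity of
order $q=p^e$ with $0\le e\le m$. By \eqref{floor}, the pole at $t=1$ is simple, with residue
$-c_m(h)/Q$.

Let $\zeta$ have order $q=p^e>1$. Put $Q'=Q/q$ and $a_i'=\{Q'a_i\}$. These are the weights of
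$h^{Q'}$, and
$$\fl{Qa_i}=q\fl{Q'a_i}+\fl{qa_i'}.$$
Consider first the factors $1-t^v$ with $q\nmid v$. At $t=\zeta$ each complete block of $q-1$
consecutive such factors has product $q$. The numerator has $Q'-1$ complete blocks and the
denominator has $Q'$. So these factors give $q^{-1}\prod_i(\zeta)_{\fl{qa'_i}}$. The remaining
factors give the form
$$\frac{\prod_i(t^q)_{\fl{Q'a_i}}}{(t^q)_{Q'}}\,\frac{dt}t,$$
which has a simple pole at $\zeta$ with residue $-c_{m-e}(h)/Q$. Hence the residue of $\eta$ at
$\zeta$ is $\omega(\zeta,h^{Q'})\,c_{m-e}(h)/Q$. Summing the residues and dividing by
$c_m(h)/Q$, we find
$$\sum_{e=1}^mw_e(h^{p^{m-e}})\,\frac{c_{m-e}(h)}{c_m(h)}\equiv1\pmod{p^m}.$$

Let $m\to\infty$ through integers with $p^m\equiv1\pmod N$. By \eqref{ratio}, the $e$-th term
tends to the scalar by which $w_eU^{-e}$ multiplies $1_h$. By Lemma \ref{trace} this term lies in
$p^{e-1}\Z_p$ for every $m$, so we may pass to the limit in the sum.
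\end{proof}

\subsection{The measures and their axioms}

\begin{theorem}\label{measure}
For every ordinary $p$ there is a unique measure $\mu$ on $\Delta$ with values in
$\Lambda\otimes W$ such that
$$Z(\beta_1\cdots\beta_k)=\int_\Delta\beta_1(\delta)\cdots\beta_k(\delta)\,d\mu(\delta)$$
for all $k\geq 0$ and $\beta_1,\dots,\beta_k\in H\otimes W$. In particular Theorem A holds.
\end{theorem}

\begin{proof}
Let $l$ be the rank of $H$, and let $\mathfrak m$ be the ideal $(T_1,\dots,T_l)$ of
$W[[T_1,\dots,T_l]]$. Extend $\varphi$ by $\varphi(T_j)=T_j^p$. On series without constant term
and with coefficients in $H\otimes W[1/p]$, define the additive operator
$$\cL=\Bigl(1-\sum_{e\ge1}p^{-e}w_e\varphi^e\Bigr)^{-1}.$$
We claim that
\begin{equation}\label{claim}
Z(\exp\cL F)\in(\Lambda\otimes W)[[T_1,\dots,T_l]]\qquad
\text{for all }F\in H\otimes\mathfrak m.
\end{equation}
If $M$ is a nonconstant monomial with a Teichm\"uller coefficient, then $\varphi(M)=M^p$, so
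$\cL(M1_h)=\ell_h(M)$. For a finite sum of such terms, the claim follows from Proposition
\ref{integral} by using one colour for each term. Modulo any power of $\mathfrak m$, these finite
sums are $p$-adically dense in $H\otimes\mathfrak m$. Each coefficient of $Z(\exp\cL F)$ is a
continuous function of finitely many coefficients of $F$. This proves \eqref{claim}.

Let $\lambda(T)=\sum_{m\ge0}T^{p^m}/p^m$ and let $\beta\in L$. Then
$\varphi^e\beta=U^{-e}\beta$. Proposition \ref{unitroot} gives
$$\cL^{-1}(\lambda(T)\beta)
=\sum_{m\ge0}\frac{T^{p^m}}{p^m}\Bigl(1-\sum_{e=1}^mw_eU^{-e}\Bigr)\beta
=\sum_{m\ge0}\frac{T^{p^m}}{p^m}\sum_{e>m}w_eU^{-e}\beta .$$
By Lemma \ref{trace}, the right side has coefficients in $H\otimes W$.

Choose a basis $b_1,\dots,b_l$ of $L$, which identifies $\Delta$ with $\Z_p^l$. By \eqref{claim},
the series $Z(\exp\sum_j\lambda(T_j)b_j)$ has coefficients in $\Lambda\otimes W$. The Artin-Hasse
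substitution $1+S_j=\exp\lambda(T_j)$ is invertible over $\Z_p$. Hence
\begin{equation}\label{iwasawa}
Z\Bigl(\exp\sum_jb_j\log(1+S_j)\Bigr)\in(\Lambda\otimes W)[[S_1,\dots,S_l]].
\end{equation}
By section 4.2, this series is $\int\prod_j(1+S_j)^{b_j(\delta)}d\mu$ for a unique measure $\mu$
with values in $\Lambda\otimes W$. Substituting $1+S_j=e^{s_j}$ and comparing coefficients gives
the required moments. A measure is determined by its moments.

For Theorem A, we may assume by linearity that each $\alpha_i$ is supported on one sector. Pair
$\mu$ with the class $\theta$ of section 2.1, and choose $D$ with
$\langle\theta,\Lambda\rangle\subset D^{-1}\Z$.
\end{proof}

Since any class on $B$ can be paired with $\mu$, the theorem also covers descendant classes
pulled back from $\M_{g,n}(|X|,A)$.

In the next statement all pairs $(g,n)$ are stable, and $\pi:\M_{g,n+1}\to\M_{g,n}$ is the
forgetful map. We write $\vartheta_1$ and $\vartheta_2$ for the separating and nonseparating
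gluing maps, and $\phi_a,\phi^a$ for dual bases of $H^*_{orb}(X;\Q)$. The signs are the usual ones
for odd classes.

\begin{theorem}\label{axioms}
The measures $\mu_{g,A}$ have the following properties.
\begin{description}
\item[Deformation Invariance Axiom] They are locally constant in smooth projective families.
\item[Point Axiom] $\mu_{g,A}(K;\alpha,1)=\mu_{g,A}(\pi_*K;\alpha)$.
\item[Divisor Axiom] For $\beta_0\in H^2(X;\Q)$ and $\beta\in H\otimes\Q$,
$$\mu_{g,A}(\pi^*K;\alpha,\beta_0+\beta)
=(\beta_0(A)+\beta(\delta))\,\mu_{g,A}(K;\alpha).$$
\item[Splitting Axioms] With $*$ denoting convolution,
\begin{align*}
\mu_{g_1+g_2,A}(\vartheta_{1*}(K_1\times K_2);\alpha,\alpha')
&=\sum_{A_1+A_2=A}\sum_a\pm\,\mu_{g_1,A_1}(K_1;\alpha,\phi_a)*
\mu_{g_2,A_2}(K_2;\phi^a,\alpha'),\\
\mu_{g+1,A}(\vartheta_{2*}K;\alpha)&=\sum_a\pm\,\mu_{g,A}(K;\alpha,\phi_a,\phi^a).
\end{align*}
\end{description}
Consequently the formula
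$\langle\alpha_1\star\alpha_2,\alpha_3\rangle_{orb}
=\sum_A\mu_{0,A}(1;\alpha_1,\alpha_2,\alpha_3)\,q^A$
defines an associative product over the Novikov ring with coefficients in $W[[\Delta]][1/p]$.
\end{theorem}

\begin{proof}
Let $s$ be a formal point of $H\otimes W[1/p]$. The transform $\mu\mapsto\int e^{s(\delta)}d\mu$ is
injective. It turns convolution into multiplication, and multiplication by $\beta(\delta)$ into
differentiation in the direction $\beta$. By Theorem \ref{measure} it sends $\mu_{g,A}(K;\alpha)$
to $\Psi_{g,A}(K;\alpha\mid e^s)$. It is therefore enough to check the axioms for these series.

Deformation invariance, the point axiom, the splitting axioms and the divisor axiom for $\beta_0$
follow from the corresponding axioms for $\Psi$ \cite{CR}, \cite{AGV}, by summing over the extra
points. The divisor axiom for $\beta$ becomes
$$\Psi_{g,A}(\pi^*K;\alpha,\beta\mid e^s)=\partial_\beta\Psi_{g,A}(K;\alpha\mid e^s),$$
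which holds by definition. Associativity follows from the first splitting axiom on $\M_{0,4}$.
\end{proof}

\begin{theorem}\label{kummer}
The congruences of Theorem C hold.
\end{theorem}

\begin{proof}
Write $\beta\in H\otimes W$ as $\sum_jy_jb_j$ with $y_j\in W$. Since $b_j(\delta)\in\Z_p$,
$$\beta(\delta)^p\equiv\sum_j\varphi(y_j)\,b_j(\delta)=(\Phi\beta)(\delta)\pmod p.$$
We have $1-\{pa_i\}\equiv1+\fl{pa_i}$ modulo $p$. By \eqref{gammadef} and \eqref{floor}, this gives
$\gamma(h)\equiv c$ modulo $p$. So the function $1_h(\delta)^p-c\,1_{h^p}(\delta)$ takes values in
$pW$. Integrate its $m$-th power, multiplied by $P$, against the $W$-valued measure
$\mu_{g,A}(K;\alpha)$.
\end{proof}

\begin{theorem}\label{HL}
If $X$ is hard Lefschetz, then every prime $p\nmid N$ is ordinary. For $p\nmid2N$ and any embedding
$\Z[\xi]\to W$, the classes $\beta_\chi$ lie in $L$. In particular Theorem D holds.
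\end{theorem}

\begin{proof}
The age of a sector is half its codimension, which is unchanged by $h\mapsto h^p$. This proves the
first claim. Let the nonzero weights of $h$ be $a$ and $1-a$. The reflection formula
\eqref{reflection} gives
$$\gamma(h)=-\Gamma_p(1-\{pa\})\,\Gamma_p(\{pa\})=(-1)^{\fl{pa}}.$$
Since $\varphi(\xi)=\xi^p$, the Frobenius sends $\chi(h)$ to $\chi(h^p)$, and it sends
$2\sqrt{-1}\sin(\pi a)=\xi^{Na}-\xi^{-Na}$ to $(-1)^{\fl{pa}}\,2\sqrt{-1}\sin(\pi\{pa\})$. Thus
$\Phi\beta_\chi=\beta_\chi$.

The series in Theorem D has coefficients in $\Q(\xi)$. Under each embedding it becomes
$\int\prod_jq_j^{\beta_{\chi_j}(\delta)}d\mu$, with exponents in $\Z_p$. So its coefficients lie in
$D^{-1}W$ at every prime of $\Q(\xi)$ not dividing $2N$.
\end{proof}

\subsection{Examples}

\begin{example}
The weighted projective space $\PP(1,1,1,3)$ has one sector of age one, with weights
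$(\frac13,\frac13,\frac13)$. Let $I_k$ be the invariant of genus zero and degree zero with $k$
insertions of $1_h$. It is an invariant of $[\C^3/\Z_3]$ and vanishes unless $3\mid k$. From
\cite{CCIT},
$$I_6=-\frac1{27},\qquad I_{12}=-\frac{1093}{729},\qquad I_{18}=-\frac{27428707}{6561}.$$
Take $n=3$. Then $\B=|X|$, $d=0$ and $\tau_0$ is the Euler characteristic, so $D=1$. In Theorem C
we may take $c=-1$ for $p=7$ and $c=8$ for $p=13$. Indeed
$$I_{12}+I_6=-\frac{7\cdot160}{3^6},\qquad
I_{18}+2I_{12}+I_6=-\frac{7^2\cdot560176}{3^8},\qquad
I_{18}-8I_6=-\frac{13\cdot2109751}{3^8}.$$
\end{example}

\begin{example}
For the same orbifold, the primes $p\equiv2\pmod3$ are not ordinary. For such $p$ there is no
bounded measure $\mu$ on $\Z_p$ and no $p$-adic constant $\Omega$ with
$I_{3+k}=\Omega^k\int x^kd\mu$ for all $k$.

Suppose there were. Since $I_6\ne0$ we have $\Omega\ne0$, so the moments of order prime to $3$
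vanish. Given $k\ge0$ and $m$, choose $\varepsilon\in\{1,2\}$ so that
$k_m=k+\varepsilon(p-1)p^m$ is prime to $3$. As $m\to\infty$, the functions $x^{k_m}$ converge
uniformly to $x^k$ on $\Z_p^\times$ and to $0$ on $p\Z_p$. Hence $\mu$ vanishes on $\Z_p^\times$.
Rescaling and repeating shows that $\mu$ is supported on $p^j\Z_p$ for every $j$. Then $I_6=0$,
a contradiction.
\end{example}

\begin{example}
Let $X=[\PP^3/\Z_2]$, where the generator changes the signs of two coordinates, and let $\beta$ be
the sector of one fixed line. The invariants of genus zero and degree zero with insertions $\beta$
are integrals of $\lambda_g\lambda_{g-1}$ over spaces of hyperelliptic curves. By \cite{FP} (see
also \cite{BG}), the series $\Psi_{0,0}(1;\beta,\beta,\beta\mid e^{s\beta})$ is a nonzero multiple
of $\tan(s/2)$. It is not entire, so it is not the transform of a compactly supported complex
measure. With $s=2\sqrt{-1}\log q$, as in Theorem D, it becomes a multiple of $(q^2-1)/(q^2+1)$.
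The expansion of this function at $q=1$ is integral at odd primes and has unbounded denominators
at the prime $2=N$.
\end{example}

\section{Appendix: Some $p$-adic Analysis}

We collect the standard facts used above. References are \cite{Ro}, \cite{La} and \cite{Ha}.

\subsection{The gamma function and Witt vectors}

Morita's function $\Gamma_p:\Z_p\to\Z_p^\times$ is the continuous function with
\begin{equation}\label{gammadef}
-\Gamma_p(1+M)=(-1)^M\frac{M!}{p^{\fl{M/p}}\,\fl{M/p}!}\qquad(M=0,1,2,\dots).
\end{equation}
It satisfies $\Gamma_p(0)=1$, and $\Gamma_p(x)$ modulo $p$ depends only on $x$ modulo $p$. For odd
$p$,
\begin{equation}\label{reflection}
\Gamma_p(x)\Gamma_p(1-x)=(-1)^{x_0},\qquad x_0\in\{1,\dots,p\},\quad x_0\equiv x\pmod p.
\end{equation}

Every element of $W$ is a convergent sum $\sum p^i[y_i]$ of Teichm\"uller representatives, and
$\varphi[y]=[y]^p$. If $\Phi$ is a bijective $\varphi$-semilinear endomorphism of a finite free
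$W$-module, then the module has a basis of fixed vectors. This is the slope zero case of the
Dieudonn\'e-Manin theorem. It applies to \eqref{Phi}, since $\gamma(h)$ is a unit.

The Artin-Hasse series $\exp\sum_{m\ge0}T^{p^m}/p^m=1+T+\cdots$ has coefficients in $\Z_p$.

\subsection{Measures and residues}

A measure on $\Z_p^l$ with values in a finite free $W$-module $M$ is a finitely additive $M$-valued
function on compact open sets. Continuous functions can be integrated against it. By Mahler's
theorem, the map
$$\mu\longmapsto\int\prod_j(1+S_j)^{x_j}\,d\mu(x)$$
is a bijection from such measures onto $M[[S_1,\dots,S_l]]$. In particular a measure is determined
by its moments. For $M=W$ the bijection takes convolution to multiplication, and the ring of
measures is the Iwasawa algebra.

\begin{lemma}\label{residue}
Let $F,G\in\Z_p[[x]]$ with $G$ not divisible by $p$. The sum of the residues of $F\,dx/G$ in the
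disc $|x|<1$ lies in $\Z_p$.
\end{lemma}

\begin{proof}
By Weierstrass preparation we may assume that $G$ is a monic polynomial, of degree $v$ say, with
all its roots in the disc. By Weierstrass division we may assume that $F$ is a polynomial of degree
less than $v$. The sum of the residues is then the coefficient of $x^{v-1}$ in $F$.
\end{proof}

\end{document}
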